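# Non-equilibrium fluctuations of non-gradient lattice gases driven by density or current reservoirs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider one-dimensional exclusion processes with arbitrary positive, finite-range, reflection-symmetric rates that are reversible for the Bernoulli measures. No gradient condition is assumed. Each end of the system is attached to a density reservoir or a current reservoir. We prove the central limit theorem around the hydrodynamic limit. We also prove that the stationary state has Gaussian fluctuations, with the long-range covariance predicted by fluctuating hydrodynamics, arbitrarily far from equilibrium. The main new input is the bound $t^{-4+\delta}$ on the Green–Kubo current autocorrelation, uniformly in the density.

## 1. Introduction

### 1.1 The problem and previous results

De Masi, Presutti, Tsagkarogiannis and Vares [DPTV] describe two ways of driving a current through a lattice gas. One can fix the densities at the boundary, or inject and remove particles at a prescribed rate. They ask for the fluctuation field and for the structure of the stationary state. Fluctuating hydrodynamics predicts the fluctuations of every diffusive lattice gas [S1, S2], but proofs have needed special structure.

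* **Time-dependent fluctuations** are known for gradient systems. See Chang–Yau [CY], Jara–Menezes [JM] and, for the model of [DPTV], Birmpa–Gonçalves–Tsagkarogiannis [BGT]. Landim and Sethuraman [LS] recently treated gradient speed-change exclusion on the torus in dimension $d\le3$. They list the non-gradient case as open.
* **Stationary fluctuations of boundary-driven systems** are known for simple exclusion and related models with linear hydrodynamics [S1, LMO, GJMN, DC]. They are also known for zero-range processes, whose stationary state is a product measure [ZR]. I know of no such result for speed-change exclusion with density-dependent diffusivity, even under the gradient condition.
* **For non-gradient exclusion**, the hydrodynamic limit [V, FUY], a rate of convergence for it [FGW], and the equilibrium fluctuations [F] are known.

We prove both the time-dependent and the stationary fluctuation theorem in one dimension, without the gradient condition.

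### 1.2 The model

Let $\eta^{x,x+1}$ be the configuration $\eta\in\{0,1\}^{\mathbb Z}$ with sites $x,x+1$ exchanged. Put $\nabla_xf(\eta)=f(\eta^{x,x+1})-f(\eta)$, and let $\tau_x$ be the shift.

Fix a function $c$ with $0<c_-\le c\le c_+$. We assume that it depends only on the sites in $[-R,R+1]\setminus\{0,1\}$ and is invariant under the reflection $y\mapsto1-y$. Put
$$c_x=\tau_xc,\qquad L=\sum_xc_x\nabla_x,\qquad P_t=e^{tL},\qquad j_x=c_x(\eta_x-\eta_{x+1}).$$
We call $[x-R,x+R+1]$ the *window* of the bond $x$. The model is *gradient* if $j_0=h-\tau_1h$ for a local function $h$. This already fails for $c=1+\eta_{-1}\eta_2$.

The Bernoulli measures $\nu_m$ are reversible. We write $E_m$, $\operatorname{Cov}_m$ and $\|\cdot\|_m$ for their expectation, covariance and $L^2$ norm. With $\chi(m)=m(1-m)$, define
$$\mathcal C_m(t)=\sum_x\operatorname{Cov}_m(j_x,P_tj_0),\qquad D(m)=E_mc-\frac1{\chi(m)}\int_0^\infty\mathcal C_m(t)\,dt,$$
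and put $\Phi(m)=\int_0^mD$ and $\sigma=\chi D$. We shall see that $c_-\le D\le c_+$ and $D\in C^2[0,1]$. Smoothness of $D$ was first proved in [B].

The finite system has sites $1,\dots,N-1$ and generator $\mathcal L$. Sites $x,x+1$ are exchanged at rate $N^2c_x$, where outside sites count as empty. Each end $b\in\{0,1\}$ carries one of the following reservoirs.

* **Density reservoir**, with $\alpha_b\in(0,1)$. At rate $N^2$ the end site is resampled from Bernoulli$(\alpha_b)$.
* **Current reservoir**, with $\kappa_b\in\mathbb R$. At rate $|\kappa_b|N$ the empty site nearest to that end is filled if $\kappa_b>0$, and the nearest occupied site is emptied if $\kappa_b<0$. Nothing happens if there is no such site. The value $\kappa_b=0$ gives a closed end.

The second mechanism is that of [DPTV] without the restriction to a window of $K$ sites; compare [DFP]. The hydrodynamic equation is
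$$\partial_t\rho=\partial_u^2\Phi(\rho),\qquad \rho=\alpha_b\ \text{ at density ends},\qquad\partial_{\rm out}\Phi(\rho)=\kappa_b\ \text{ at current ends},\tag{1.1}$$
where $\partial_{\rm out}$ is the outward derivative. A test function is *admissible* if $\varphi(b)=0$ at density ends and $\varphi'(b)=0$ at current ends. Put
$$\pi=\frac1N\sum_x\eta_x\delta_{x/N},\qquad Y_t(\varphi)=\sqrt N\,\langle\pi_t-\rho_t,\varphi\rangle,$$
$$\gamma_t(\varphi,\psi)=2\int_0^1\sigma(\rho_t)\varphi'\psi'\,du+\sum_{\text{current ends}}|\kappa_b|\,\varphi(b)\psi(b).$$
Let $s\mapsto\mathcal T_{s,t}\varphi$ be the admissible solution of $\partial_s\varphi_s+D(\rho_s)\varphi_s''=0$ with $\varphi_t=\varphi$. Let $\|\cdot\|_{-1}$ be the norm dual to $H^1(0,1)$.

### 1.3 Results

**Theorem 1 (time-dependent fluctuations).** Let $\rho\in C^{1,2}([0,t_*]\times[0,1])$ solve (1.1) and take values in $(0,1)$. Assume $\mathbb E\|\pi_0-\rho_0\|_{-1}^2=O(1/N)$. Then the variables
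$$Y_t(\varphi)-Y_0(\mathcal T_{0,t}\varphi),\qquad t\le t_*,\quad\varphi\in C_c^\infty(0,1),$$
converge in finite-dimensional distributions to a centred Gaussian family with covariance
$$\int_0^{t\wedge t'}\gamma_s(\mathcal T_{s,t}\varphi,\mathcal T_{s,t'}\psi)\,ds.$$
They are asymptotically independent of the initial configuration.

The hypothesis covers product measures with profile $\rho_0$, and also suitable deterministic configurations. When $Y_0$ converges, the limit is the Ornstein–Uhlenbeck process
$$\partial_tY=\partial_u^2\big(D(\rho)Y\big)+\partial_u\big(\sqrt{2\sigma(\rho)}\,\dot W\big),$$
with an additional white-noise influx at each current reservoir.

**Theorem 2 (stationary state).** Suppose that at least one end is a density reservoir, and that (1.1) has a stationary solution $\bar\rho:[0,1]\to(0,1)$. The second condition is automatic for two density reservoirs. Under the unique stationary measure $\mu_N$, the variables $\sqrt N\langle\pi-\bar\rho,\varphi\rangle$, $\varphi\in C_c^\infty(0,1)$, converge jointly to a centred Gaussian field with variance
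$$\int_0^\infty\gamma(\varphi_t,\varphi_t)\,dt,\qquad\varphi_t=e^{tD(\bar\rho)\partial_u^2}\varphi .$$
Here the semigroup has the admissible boundary conditions. For two density reservoirs the variance equals
$$\int_0^1\chi(\bar\rho)\varphi^2\,du+\int_0^\infty\!\!\int_0^1\partial_u^2[\sigma(\bar\rho)]\,\varphi_t^2\,du\,dt,\tag{1.2}$$
and Fourier's law holds in the form $N\mu_N(j_x)=\Phi(\alpha_0)-\Phi(\alpha_1)+o(N^{-1/2})$.

The second term of (1.2) is the predicted long-range correlation. For $c\equiv1$ it equals $-(\alpha_0-\alpha_1)^2\langle\varphi,(-\partial_u^2)^{-1}\varphi\rangle$, which is Spohn's formula.

**Theorem 3 (long-time tail).** For every $\delta>0$ there is $C_\delta$ such that
$$0\le\mathcal C_m(t)\le C_\delta\,\chi(m)(1+t)^{-4+\delta}\qquad\text{for all } m\in(0,1),\ t\ge0.$$

The exponent $4$ is what power counting gives for the cubic term $(\partial_u\rho)^3$ in the current, identified in [MOH]. We do not prove a matching lower bound.

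The results are limited to dimension one, reflection-symmetric rates and finite-dimensional distributions. They do not cover the nonlinear boundary condition produced by a fixed window $K$.

### 1.4 Method and conventions

Theorem 3 is proved by a compactness iteration in the spirit of Avellaneda–Lin [AL], carried out in the orthogonal-polynomial representation of the dynamics. It yields a decomposition of the current that does not depend on the density and has error $o(N^{-1/2})$. At that accuracy the basic entropy production bound of [GPV] suffices in the bulk. We combine it with an $H^{-1}$ estimate and the logarithmic Sobolev inequality, following the strategy of [CY]. The boundary layer is controlled by a conditional version of an argument of Holley–Stroock [HS].

We write $A\lesssim B$ for $A\le CB$, and $c_1$ for small positive constants. We write $A\preceq B$, or $A=\tilde O(B)$, if $|A|\le C_\delta N^\delta B$ for every $\delta>0$. In Section 3, $\ell$ replaces $N$ in this definition. *Negligible* means smaller than every negative power.

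For a finite measure $\mu$ of mass $|\mu|$, put
$$I_x(\mu)=\sum_\eta\Big(\sqrt{\mu(\eta^{x,x+1})}-\sqrt{\mu(\eta)}\Big)^2 .$$
If $g$ changes sign under the exchange at $x$, symmetrization gives
$$|\mu(g)|\le\big(I_x(\mu)\,\mu(g^2)\big)^{1/2}.\tag{1.3}$$
Symmetrization also gives $\mu(c_x\nabla_x\log\mu)\le-c_1I_x(\mu)$. Relative entropy is denoted by $H$.

The *canonical measure* of density $m$ on an interval $\Lambda$ is the uniform measure on configurations with $m|\Lambda|$ particles. We use the following standard facts about it.

* **(F1)** Uniformly in $m$, $\operatorname{Ent}(f)\lesssim|\Lambda|^2\sum_xE(\nabla_x\sqrt f)^2$ [Y, LY].
* **(F2)** It is at most $(|\Lambda|+1)\nu_m$ and obeys Hoeffding's inequality. Its marginal on $k$ sites is within $4k/|\Lambda|$ of $\nu_m$ in total variation [DF]. By Stirling's formula, the density of this marginal with respect to $\nu_m$ is bounded by a universal constant if $k\le|\Lambda|/2$. That density is $1+O(k^2/|\Lambda|)$ if $k^2\le|\Lambda|$ and $m$ stays away from $0$ and $1$.

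## 2. Proof of Theorem 3

### 2.1 Representation on finite sets

The products $\prod_{x\in A}\big((\eta_x-m)/\sqrt\chi\big)$ form an orthonormal basis of $L^2(\nu_m)$. They identify this space with $\mathcal F=\ell^2(\text{finite subsets of }\mathbb Z)$. In this basis $\nabla_xf(A)=f(A^{x,x+1})-f(A)$, and multiplication by $\eta_x$ acts at site $x$ by the projection
$$\begin{pmatrix}m&\sqrt\chi\\ \sqrt\chi&1-m\end{pmatrix}.$$
Thus $c$ becomes a symmetric matrix with spectrum in $[c_-,c_+]$, which changes $A$ only within $[-R,R+1]\setminus\{0,1\}$. This matrix is continuous in $m\in[0,1]$, including the endpoints.

Let $\mathcal H$ be the space of translation-invariant functions on nonempty finite sets, with $\|f\|^2=\sum_{[A]}f(A)^2$. The sum runs over translation classes. A centred local function $f$ defines $\hat f(A)=\sum_xf(A+x)$, and $\|\hat f\|^2=\sum_x\operatorname{Cov}_m(f,\tau_xf)$.

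As is standard [S2, Part II, Ch. 7], $P_t$ induces a self-adjoint contraction semigroup on $\mathcal H$, with the local functions as a core. Its Dirichlet form is
$$\mathcal E(f,g)=\tfrac12\langle\nabla_0f,c\nabla_0g\rangle_{\mathcal F}.$$
It is comparable to the form $\mathcal E_0$ obtained for $c\equiv1$, which is diagonal in the *degree* $|A|$. We write $f_n$ for the part of $f$ of degree $n$.

Let $\mathbf e=1_{\{0\}}-1_{\{1\}}\in\mathcal F$ and $\hat\jmath=\widehat{c\mathbf e}$. Then $\mathcal C_m(2t)=\chi\|P_t\hat\jmath\|^2$. Let $\mathcal G$ be the closure in $\mathcal F$ of the gradients $\nabla_0f$ of finitely supported $f\in\mathcal H$. Since $\langle c\mathbf e,\nabla_0f\rangle_{\mathcal F}=-2\langle\hat\jmath,f\rangle$, the spectral theorem gives
$$D=\tfrac12\min_{\omega\in\mathbf e+\mathcal G}\langle\omega,c\omega\rangle=(c\omega_*)(\{0\}).\tag{2.1}$$
Here the minimizer $\omega_*$ is characterized by $c\omega_*\perp\mathcal G$. Since $\mathbf e\perp\mathcal G$, we have $c_-\le D\le c_+$.

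Call $f\in\mathcal H$ *odd* if $f(-A)=-f(A)$. By reflection symmetry, $\hat\jmath$ is odd and $P_t$ preserves oddness. Odd functions vanish in degrees $1$ and $2$.

Let $d(A)$ be the diameter of $A$. For $r\ge1$ put $\|f\|_{(r)}=\|e^{d/r}f\|$. The next lemma is a Davies-type estimate; compare [JLQY].

**Lemma 2.1.** We have $\|P_tf\|_{(r)}\le e^{Ct/r^2}\|f\|_{(r)}$. The same bound holds in $\mathcal F$, with $d(A)$ replaced by $\max_{x\in A}|x|$, for the dynamics restricted to any finite set of bonds.

*Proof.* The symmetric matrix $\mathsf K=-c\nabla_0$ has bounded entries. They vanish unless $A$ and $B$ both meet the window of bond $0$ and agree outside it. For $w=\min(e^{d/r},k)$,
$$\mathcal E(f,w^2f)-\mathcal E(wf,wf)=\tfrac12\sum_{A,B}\mathsf K(A,B)\,(w(A)-w(B))^2f(A)f(B).$$
A term can be nonzero only if $A$ and $B$ each have an extreme point in the window. Each translation class has boundedly many such representatives, and $|d(A)-d(B)|\lesssim1$. So the right side is $O(r^{-2}\|wf\|^2)$.

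It follows that $\partial_t\|wP_tf\|^2\le Cr^{-2}\|wP_tf\|^2$. Now let $k\to\infty$. In $\mathcal F$, sum the same identity over the bonds. Only boundedly many bonds contribute for each $A$. ∎

### 2.2 The scaling limit

A class $[\{x_1<\dots<x_n\}]$ is determined by its gaps, which form a point of $\mathbb N^{n-1}$. Rescale $f_n$ isometrically to the function $r^{(n-1)/2}f_n(\lceil rz\rceil)$ on the chamber $(0,\infty)^{n-1}$. Write $\partial_i$ for the derivative in the position of the $i$-th particle, and $\Delta=\sum_i\partial_i^2$.

**Lemma 2.2.** Let $r\to\infty$ along a sequence, with densities $m_r\to m_*\in[0,1]$. Let $f^r$ be odd, with $\|f^r\|_{(r)}+r^2\|Lf^r\|\lesssim1$. Suppose that the rescalings of $f^r$ and $r^2Lf^r$ converge weakly to $f$ and $g$. Then $\|f^r\|\to\|f\|$, and $g_n=D_*\Delta f_n$ with Neumann boundary conditions. Here $D_*$ is given by (2.1) at $m_*$.

*Proof.* Note that $r^2\mathcal E_0(f^r,f^r)\lesssim1$.

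**Step 1: compactness.** Let $s(A)=\sum_{\{x,y\}\subset A}(x-y)^2$ and $|A|=n$. Each pair contributes at least $4$ to $\sum_x\nabla_xs(A)$. Also $\sum_x(\nabla_xs(A))^2\lesssim n^3(d(A)+1)^2$. Multiply the first bound by $f^r_n(A)^2$, sum by parts, and apply Cauchy–Schwarz:
$$\sqrt n\,\|f^r_n\|^2\lesssim\mathcal E_0(f^r_n,f^r_n)^{1/2}\,\|(d+1)f^r_n\|.$$
Hence $\sum_{n\ge n_0}\|f_n^r\|^2\lesssim n_0^{-1/2}$. The weighted norm controls large diameters.

In a fixed degree, $\mathcal E_0$ is equivalent to the nearest-neighbour energy on $\mathbb N^{n-1}$. Indeed, the $i$-th gap can be increased by moving the first $i$ particles to the left one at a time. Rellich's theorem now gives strong convergence and $f_n\in H^1$.

**Step 2: the weak equation.** Fix $n$ and $i$. Use as coordinates the set $y$ of positions of the other particles relative to the $i$-th. The rescalings of
$$r\,\nabla_0f^r(\{0\}\cup y)\qquad\text{and}\qquad r\,(c\nabla_0f^r)(\{0\}\cup y)$$
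are bounded in $L^2$. The first converges weakly to $\partial_if_n$. Along a subsequence, the second converges weakly to some $q_i$.

Let $\psi$ be smooth and compactly supported on the *closed* chamber. Testing $-\langle Lf^r,\cdot\rangle=\mathcal E(f^r,\cdot)$ with the discretization of $\psi$ gives
$$-\int g_n\psi=\sum_i\int q_i\,\partial_i\psi .$$
It remains to prove that $q_i=D_*\partial_if_n$ almost everywhere.

**Step 3: the local structure near one particle.** Take $\psi$ smooth and compactly supported in the *open* chamber. Put $\psi_r(y)=r^{-(n-1)/2}\psi(y/r)$. On its support, the points of $y$ are at distance of order $r$ from each other and from $0$. For finite $B$ define
$$U^r(B)=r\sum_y\psi_r(y)f^r(B\cup y).$$
By Cauchy–Schwarz, $\limsup_r\sum_B(\nabla_0U^r(B))^2\le C$ for every finite family of sets $B$, with $C$ independent of the family. Along a subsequence, therefore, $\nabla_0U^r$ converges pointwise to some $\omega\in\mathcal F$. By construction,
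$$\omega(\{0\})=\int\psi\,\partial_if_n,\qquad(c\omega)(\{0\})=\int\psi\,q_i.\tag{2.2}$$

A fixed shift of $y$ changes $\psi_r$ by $O(1/r)$ in $\ell^2$, so $\nabla_xU^r(B)\to\omega(B-x)$. Thus in each degree $k$ there is a function $U$ with $\nabla_xU(B)=\omega(B-x)$.

The difference $U(B+1)-U(B)$ has zero gradient, so it is constant. It is also a sum of $k$ values of $\omega$, at sets of diameter at least $d(B)-1$. For $k\ge2$ we let $d(B)\to\infty$ and find that the constant is zero.

So for $k\ge2$, $U$ is a function of the gaps and has finite energy. Extend it by reflection to $\mathbb Z^{k-1}$. There the Fourier transform shows that finitely supported functions are dense for the energy seminorm. Hence
$$\omega\in\omega(\{0\})\,\mathbf e+\mathcal G.\tag{2.3}$$

Now let $h=1_{[B_1]}$ with $|B_1|\ge2$, and put $\Psi^r=r^{-1}\sum_y\psi_r(y)1_{[B_1\cup y]}$. Then $\|\Psi^r\|=O(1/r)$, so $r^2\mathcal E(f^r,\Psi^r)\to0$. Moving a point of $y$, or shifting $y$ by a bounded amount, changes $\psi_r$ by $O(1/r)$ in $\ell^2$. Therefore
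$$r\nabla_0\Psi^r=\sum_{B,y}\nabla_0h(B)\,\psi_r(y)\,1_{B\cup y}+O(1/r)\quad\text{in }\mathcal F.$$
In the limit we get $\langle c\omega,\nabla_0h\rangle=0$, so $c\omega\perp\mathcal G$. With (2.3), this gives $\omega=\omega(\{0\})\,\omega_*$. By (2.1) and (2.2), $q_i=D_*\partial_if_n$. ∎

**Lemma 2.3.** There is $C$ such that, for every $t\ge2$,
$$\limsup_{r\to\infty}\ \sup_m\ \sup_{f\text{ odd}}\ \frac{\|P_{tr^2}f\|}{\|f\|_{(r)}}\le Ct^{-2}.$$

*Proof.* Take any sequences $m_r$ and $f^r$, with $f^r$ odd and $\|f^r\|_{(r)}=1$. Put $f^r(s)=P_{sr^2}f^r$. The spectral theorem gives $\|\partial_s^kf^r(s)\|\le C_ks^{-k}$. So, along a subsequence, $m_r$ converges and the rescalings of $f^r(s)$ and $\partial_sf^r(s)$ converge weakly for every $s>0$.

By Lemmas 2.1 and 2.2, $\|f^r(s)\|\to\|f(s)\|$, where
$$f(t)=e^{(t-1)D_*\Delta}f(1),\qquad\|e^df(1)\|\le C.$$
Extend $f_n(1)$ symmetrically to $\{x\in\mathbb R^n:\sum x_i=0\}$. The Neumann flow becomes the free heat flow, and the extension is odd under $x\mapsto-x$.

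For $3\le n\le8$, the moments of orders $0$ and $2$ vanish by oddness. Those of order $1$ vanish by permutation symmetry. So the Fourier transform is $O(|k|^3)$, and the $L^2$ norm decays like $t^{-3/2-(n-1)/4}\le t^{-2}$.

For $n\ge9$, let $E$ be the $8$-dimensional subspace supported on the first nine coordinates. The projection of $x$ on $E$ has norm at most $3d(x)$. Use the $L^1\to L^2$ heat kernel bound along $E$ and contractivity along $E^\perp$. This gives $\|f_n(t)\|\le Ct^{-2}\|e^df_n(1)\|$, with $C$ independent of $n$. ∎

### 2.3 Iteration

Fix a small $\theta>0$ and let $Q\ge1/\theta$. Hölder's inequality gives $\|g\|_{(Qr)}\le\|g\|^{1-\theta}\|g\|_{(\theta Qr)}^\theta$. By Lemmas 2.1 and 2.3, for odd $f$ and $r\ge r_0(Q)$,
$$\|P_{Q^2r^2}f\|_{(Qr)}\le C_\theta Q^{-4(1-\theta)}\|f\|_{(r)}\le Q^{-4+5\theta}\|f\|_{(r)},$$
provided $Q$ is fixed large enough.

Apply this at $r=r_0,Qr_0,Q^2r_0,\dots$, starting from $\hat\jmath$. After $k$ steps the elapsed time is of order $Q^{2k}$. Hence $\|P_t\hat\jmath\|\lesssim(1+t)^{-2+5\theta/2}$ uniformly in $m$. This proves Theorem 3. ∎

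## 3. A density-independent decomposition of the current

Let $\ell$ be large and even. Let $\xi$ and $\xi'$ be the configurations in the left and right halves of the box $(-\ell,\ell]$. Write $|\xi|$ for the number of particles and $\bar\xi=|\xi|/\ell$. Put
$$J=\sum_{-\ell/2<x\le\ell/2}j_x.$$
Let $\partial$ be the set of bonds that touch the box but whose window is not contained in it. Its size is bounded.

**Proposition 3.1.** We have $D\in C^2[0,1]$. There are functions $F(\xi,\xi')$, $V(\xi,\xi')$ and $a(\xi)$, not depending on $m$, such that
$$J+LF=a(\xi)-a(\xi')+V+Z,\qquad Z=\sum_{x\in\partial}c_x\nabla_xF,\tag{3.1}$$
and the following bounds hold uniformly in $m\in[0,1]$.

1. $\|F\|_\infty\lesssim\ell^2$ and $\nu_m(|F|>s)\le2e^{-c_1s^2/\ell^3}$. For $x\in\partial$, $\|\nabla_xF\|_m$ is negligible.
2. $E_mV=0$, $\|V\|_m\preceq\ell^{-7/2}$ and $\|V\|_\infty\preceq1$.
3. $|E_ma-\Phi(m)|\preceq\ell^{-7/2}$ and $\|a-\Phi(\bar\xi)\|_\infty\preceq\ell^{-1/2}$.
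4. $E_m\sum_x(\nabla_xF)^2\lesssim\ell$, and $E_mG=2\sigma(m)+o(1)$, where
$$G=\frac1\ell\sum_{-\ell/2<x\le\ell/2}c_x\Big(\eta_x-\eta_{x+1}+\sum_k\nabla_x\tau_{k\ell}F\Big)^2.$$

*Proof.* By continuity we may assume $0<m<1$. Let $L'$ be the part of $L$ given by the bonds whose window lies in the box, and let $P'_t=e^{tL'}$. With $T=\ell^2/\log^4\ell$, put
$$W=\frac1T\int_T^{2T}P'_tJ\,dt,\qquad F=\frac1T\int_T^{2T}\!\!\int_0^tP'_sJ\,ds\,dt.$$
Then $J+LF=W+Z$.

**Step 1: crude bounds.** Let $\mu$ be a law on the box and $H=H(\mu|\nu_m)$. Entropy dissipation bounds $\int_0^\infty\sum_xI_x(\mu P'_t)\,dt$ by $CH$, where the sum is over the bonds of $L'$. By (1.3),
$$|\mu(F)|\lesssim\sqrt{\ell TH},\qquad|\mu(W)|\lesssim\sqrt{\ell H/T}.$$
Taking point masses and $m=1/2$ gives $\|F\|_\infty\lesssim\ell^2$ and $\|W\|_\infty\preceq1$.

Put $a_m(\xi)=E_m[W\mid\xi]$. Taking for $\mu$ the measure $\nu_m$ conditioned on a level set gives
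$$\nu_m(|F|>s)\le2e^{-c_1s^2/(\ell T)},\qquad\nu_m(|W|>s)\vee\nu_m(|a_m|>s)\le2e^{-c_1s^2T/\ell}.\tag{3.2}$$

**Step 2: use of Theorem 3.** Apply Lemma 2.1 in $\mathcal F$ with $r=\sqrt T$. For $x\in\partial$ and $t\le2T$ it gives
$$\|\nabla_xP'_tJ\|_m\lesssim\sqrt\chi\,\ell\,e^{-\ell/(2\sqrt T)}.$$
This is $\sqrt\chi$ times a negligible quantity, and item 1 follows.

Put $\langle\!\langle f,g\rangle\!\rangle=\sum_k\operatorname{Cov}_m(f,\tau_{k\ell}g)$. The semigroup $P_t$ contracts the associated seminorm. By Duhamel's formula, $P_tJ-P'_tJ$ has seminorm $\sqrt\chi$ times a negligible quantity for $t\le2T$. Since $\langle\!\langle J,P_tJ\rangle\!\rangle=\ell\,\mathcal C_m(t)$, Theorem 3 gives
$$\langle\!\langle W,W\rangle\!\rangle\preceq\chi\ell^{-7},\qquad\langle\!\langle J,F\rangle\!\rangle=\ell\chi\big(E_mc-D(m)+\tilde O(\ell^{-6})\big).\tag{3.3}$$

Let $\mathsf x=\sum_{|y|\le2\ell}y\eta_y$. Then $\operatorname{Cov}_m(J,\mathsf x)=-\ell\chi E_mc$ and $\operatorname{Cov}_m(LF,\mathsf x)=\langle\!\langle J,F\rangle\!\rangle$. Therefore
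$$-(\ell\chi)^{-1}\operatorname{Cov}_m(W,\mathsf x)=D(m)+\tilde O(\ell^{-6}).\tag{3.4}$$
The left side is a polynomial in $m$ of degree at most $2\ell$. By Markov's inequality for polynomials, two derivatives cost a factor $O(\ell^4)$. Summing successive differences along $\ell=2^k$ shows that $D\in C^2[0,1]$.

**Step 3: the decomposition at a fixed density.** Put $V_m=W-a_m(\xi)+a_m(\xi')$. Write $W$ as the orthogonal sum of $E_m[W|\xi]$, $E_m[W|\xi']$ and a remainder. Expanding both sides shows that
$$\|V_m\|_m^2=\langle\!\langle W,W\rangle\!\rangle\preceq\chi\ell^{-7}.\tag{3.5}$$
Inserting $W=a_m(\xi)-a_m(\xi')+V_m$ into (3.4) gives
$$\chi^{-1}\operatorname{Cov}_m(a_m,|\xi|)=D(m)+\tilde O(\ell^{-3}).$$
Differentiating the Bernoulli weights of $\xi'$, we get
$$\partial_ma_m(\xi)=-\chi^{-1}\operatorname{Cov}_m(a_m,|\xi|)+\chi^{-1}E_m\big[V_m\,(|\xi'|-m\ell)\,\big|\,\xi\big].$$
So $\tilde a_m=a_m+\Phi(m)$ satisfies
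$$\|\partial_m\tilde a_m\|_m\preceq\ell^{-3}.\tag{3.6}$$

**Step 4: removing the dependence on $m$.** Put $a^0(\xi)=\tilde a_{\bar\xi}(\xi)$. The likelihood $m\mapsto\nu_m(\xi)$ is unimodal, with its maximum at $\bar\xi$. Hence
$$\nu_m(\xi)\le\nu_{m'}(\xi)\quad\text{whenever $m'$ lies between $m$ and $\bar\xi$.}\tag{3.7}$$
Let $h=\ell^{-1/2}\log\ell$. The event $|\bar\xi-m|>h$ has negligible probability. Outside it, write $a^0-\tilde a_m=\int_m^{\bar\xi}\partial_{m'}\tilde a_{m'}\,dm'$. Cauchy–Schwarz, (3.7) and (3.6) give
$$\|a^0-\tilde a_m\|_m^2\le h\int_{|m'-m|\le h}\|\partial_{m'}\tilde a_{m'}\|_{m'}^2\,dm'+\text{negligible}\preceq\ell^{-7}.$$

By (3.7) again,
$$\nu_m(|a_{\bar\xi}(\xi)|>s)\le\sum_{k=0}^\ell\nu_{k/\ell}(|a_{k/\ell}|>s).$$
By (3.2), this is negligible for $s=\ell^{-1/2}\log^3\ell$. Define $a$ as $\Phi(\bar\xi)$ plus the truncation of $a_{\bar\xi}(\xi)$ at this level, and put $V=W-a(\xi)+a(\xi')$. Then $\|a-\tilde a_m\|_m\preceq\ell^{-7/2}$. With (3.5) and $E_mW=0$, this proves items 2 and 3.

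**Step 5: the energy.** We have $-E_m[FL'F]=E_m[FJ]-E_m[FW]$. The first term is at most $C\big(\ell E_m\sum_x(\nabla_xF)^2\big)^{1/2}$. The second is $O(\ell)$ by (3.2). This gives the first bound in item 4.

Expanding the square in $G$, and using $LF=W+Z-J$, gives
$$\ell E_mG=2\ell\chi E_mc-4\langle\!\langle J,F\rangle\!\rangle-2\langle\!\langle LF,F\rangle\!\rangle=2\ell\chi E_mc-2\langle\!\langle J,F\rangle\!\rangle-2\langle\!\langle W+Z,F\rangle\!\rangle .$$
By (3.3) and $\|F\|_m\lesssim\ell^{3/2}$, this equals $2\ell\sigma(m)+o(\ell)$. ∎

## 4. Static estimates in the finite system

Fix an even $\ell\asymp N^{7/40}$ and put $\varepsilon=N^{-11/20}$. Then
$$(\ell/N)^{2/3}\asymp\varepsilon,\qquad\ell^{5/2}/N+\ell^{-7/2}+\ell^{1/2}N^{-2/3}\lesssim\varepsilon,\qquad\ell^{-3}\asymp N^{-21/40}.$$
Throughout, $\rho$ denotes $\rho_t$ or $\bar\rho$. It is Lipschitz and bounded away from $0$ and $1$. From now on $\|\cdot\|$ is the norm of $L^2(0,1)$.

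**Blocks.** Let $B_k=(k\ell,(k+1)\ell]$ for $1\le k\le p=\lfloor N/\ell\rfloor-2$, and let $u_k=k\ell/N$. Let $a_k$ be $a$ evaluated on $B_k$. For $2\le k\le p$, let $J_k,F_k,V_k,Z_k$ be the shifts of $J,F,V,Z$ by $k\ell$. Define $G_k$ in the same way for $3\le k\le p-1$.

**Cells.** Group the blocks into *cells of level $i$*, each made of $2^i$ consecutive blocks, with the last cell absorbing the remainder. These partitions are nested, and each cell of positive level has two or three children. Stop at the *top cells*, of length $\asymp N^{2/3}$. Write $m_\Lambda$ for the empirical density in $\Lambda$.

On $(u_k,u_{k+1}]$, let $\mathfrak a=a_k$ and let $\mathfrak m$ be the density of the top cell containing $B_k$. Extend both step functions as constants up to the endpoints of $[0,1]$. Put
$$v=\mathfrak m-\rho.$$

**Fisher information.** At a left density end, put $j_0=\alpha_0-\eta_1$ and
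$$I_0(\mu)=\sum_{\eta:\eta_1=0}\Big(\sqrt{\alpha_0\,\mu(\eta)}-\sqrt{(1-\alpha_0)\,\mu(\eta+\delta_1)}\Big)^2.$$
At a right density end, put $j_{N-1}=\eta_{N-1}-\alpha_1$ and define $I_{N-1}$ in the same way. At current ends, set these quantities to zero. Then $|\mu(j_x)|\lesssim(|\mu|I_x)^{1/2}$ for all $x$. Put
$$I=N\sum_{x=0}^{N-1}I_x,\qquad S=\sum_{x\text{ within }4\ell\text{ of a density end}}I_x,\qquad I_\Lambda=\sum_{\{x,x+1\}\subset\Lambda}I_x.$$
For a weight $w>0$, reading $\nabla_0$ and $\nabla_{N-1}$ as flips of the end sites,
$$I_x(w\mu)\lesssim\|w\|_\infty I_x(\mu)+\|\nabla_x\sqrt w\|_\infty^2\,|\mu|.\tag{4.1}$$

Let $\mu^\Lambda$ be the average of $\mu$ over permutations of an interval $\Lambda$. By (F1),
$$\sum_\eta\big(\sqrt\mu-\sqrt{\mu^\Lambda}\big)^2\le H(\mu|\mu^\Lambda)\lesssim|\Lambda|^2I_\Lambda.\tag{4.2}$$
For $g\ge0$, the triangle inequality then gives
$$\big|\mu(g)^{1/2}-\mu^\Lambda(g)^{1/2}\big|\lesssim\big(\|g\|_\infty|\Lambda|^2I_\Lambda\big)^{1/2}.\tag{4.3}$$

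Suppose instead that $g$ depends on at most half the sites of $\Lambda$, and that $E_mg=0$ for all $m$. Then $\mu^\Lambda(g)=0$. Write $\mu-\mu^\Lambda=2\sqrt{\mu^\Lambda}(\sqrt\mu-\sqrt{\mu^\Lambda})+(\sqrt\mu-\sqrt{\mu^\Lambda})^2$ and use (F2). This gives
$$|\mu(g)|\lesssim\sup_m\|g\|_m\,\big(|\mu||\Lambda|^2I_\Lambda\big)^{1/2}+\|g\|_\infty|\Lambda|^2I_\Lambda.\tag{4.4}$$

### 4.1 The corrected density field

For admissible $\varphi$ define
$$X(\varphi)=\langle\pi-\rho,\varphi\rangle+N^{-2}\sum_k\varphi'(u_k)F_k .$$
The correction is $O(\|\varphi'\|_\infty\ell/N)$.

For a current end $b$ with $\kappa_b\ne0$, let $y_b\in(0,1)$ be the macroscopic position of the site that the reservoir would change. If there is no such site, let $y_b$ be the opposite endpoint, and read $\varphi(y_b)$ as $0$ in the next formula. Put
$$\operatorname{Res}(\varphi)=\sum_b\kappa_b\big(\varphi(y_b)-\varphi(b)\big),\qquad d_b=|y_b-b|.$$
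Between $y_b$ and $b$ the system is full or empty. On that interval, except within $O(N^{-1/3})$ of $y_b$, the function $v$ has the sign of $\kappa_b$ and $|v|\ge c_1$. Hence
$$d_b\lesssim N^{-1/3}+\|v\|^2.\tag{4.5}$$

**Lemma 4.1 (drift).** For time-independent admissible $\varphi$,
$$(\partial_t+\mathcal L)X(\varphi)=\langle\varphi'',\mathfrak a-\Phi(\rho)\rangle+\operatorname{Res}(\varphi)+\operatorname{Err}(\varphi),$$
where, for every finite measure $\mu$,
$$|\mu(\operatorname{Err}(\varphi))|\preceq\|\varphi'\|_\infty\Big[\big(\ell^{-3}\sqrt I+\sqrt{\ell S}\big)\sqrt{|\mu|}+\varepsilon(I+|\mu|)\Big]+\|\varphi''\|_\infty\frac\ell N\sqrt{I|\mu|}.$$

*Proof.* The exchanges and the density reservoirs contribute
$$\sum_{x=0}^{N-1}N\big(\varphi(\tfrac{x+1}N)-\varphi(\tfrac xN)\big)j_x+\sum_k\varphi'(u_k)LF_k=\sum_x\theta_xj_x+\sum_k\varphi'(u_k)(J_k+LF_k).\tag{4.6}$$
Here $|\theta_x|\lesssim\|\varphi''\|_\infty\ell/N$, except within $4\ell$ of a density end, where $|\theta_x|\lesssim\|\varphi'\|_\infty$.

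Insert (3.1), sum by parts, and subtract the weak form of (1.1). The result is the stated identity, with
$$\begin{aligned}\operatorname{Err}(\varphi)={}&\sum_x\theta_xj_x+\sum_k\varphi'(u_k)(V_k+Z_k)+O(\|\varphi'\|_\infty\ell^2/N)\\&+\varphi'(0)\big(a_1-\Phi(\rho(0))\big)-\varphi'(1)\big(a_p-\Phi(\rho(1))\big).\end{aligned}$$
The $O(\cdot)$ term is the action of the current reservoirs on the $F_k$. The sum $\sum\theta_xj_x$ is bounded by Cauchy–Schwarz.

*The terms $V_k$.* Apply (4.4) on intervals $\Lambda$ of length $6\ell$ and sum over $k$:
$$\sum_k|\mu(V_k)|\preceq\ell^{-3}\sqrt{I|\mu|}+\ell^2I/N.$$

*The terms $Z_k$.* Let $x$ be a bond appearing in $Z_k$, and put $g=c_1(\nabla_xF_k)^2/\ell^3$. By Proposition 3.1(1) and (F2), $\mu^\Lambda(e^g-1)$ is a negligible multiple of $|\mu|$. The entropy inequality $\mu(g)\le H(\mu|\mu^\Lambda)+\mu^\Lambda(e^g-1)$ and (4.2) give
$$\mu\big((\nabla_xF_k)^2\big)\lesssim\ell^5I_\Lambda+\text{negligible}\cdot|\mu|.$$
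By (1.3), $\sum_k|\mu(Z_k)|\lesssim\ell^{5/2}N^{-1}(I+|\mu|)$.

*The end terms.* They vanish at current ends. At a density end, let $\mu'$ be $\mu$ with the nearest $4\ell$ sites resampled from $\nu_{\alpha_b}$. Any of these sites can be flipped by carrying its value to the end, flipping it, and carrying it back. The Poincaré inequality for product measures therefore gives $\sum(\sqrt\mu-\sqrt{\mu'})^2\lesssim\ell^2S$.

By Proposition 3.1(3), $\|a-\Phi(\alpha_b)\|_{\alpha_b}\preceq\ell^{-1/2}$. The argument for (4.4) now bounds the end term by
$$\|\varphi'\|_\infty\,\tilde O\big(\sqrt{\ell S|\mu|}+\ell^2S+\ell^{-7/2}|\mu|\big).$$
Since $S\le I/N$, the lemma follows. ∎

In the rest of this section, $\mu$ is a probability measure.

### 4.2 Linearization

The multiscale argument in the next proof is of the type used in [GJ].

**Lemma 4.2.** For Lipschitz $g$,
$$\big|\mu\big(\langle g,\mathfrak a-\Phi(\rho)\rangle-\langle\pi-\rho,D(\rho)g\rangle\big)\big|\preceq\|g\|_{W^{1,\infty}}\big(\varepsilon(1+I)+\mu\|v\|^2\big).$$

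*Proof.* Assume $\|g\|_{W^{1,\infty}}\le1$. For a cell $\Lambda$ of length $M$, let $\psi_\Lambda$ be the canonical mean of $a$ in $\Lambda$ at density $m_\Lambda$. Let $g_\Lambda$ be the average of $g(u_k)$ over the blocks of $\Lambda$.

Under both the canonical and the Bernoulli measure, $|a-\Phi(m_\Lambda)|\preceq\ell^{-1/2}$ outside an event of negligible probability. By (F2) and Proposition 3.1(3),
$$|\psi_\Lambda-\Phi(m_\Lambda)|\preceq\ell^{-1/2}\,\frac\ell M+\ell^{-7/2}\lesssim\frac{\ell^{1/2}}M.\tag{4.7}$$

Put $U_\Lambda=g_\Lambda(a_k-\psi_\Lambda)$ if $\Lambda=B_k$. For higher cells put
$$U_\Lambda=\sum_{\text{children }\Lambda'}\frac{|\Lambda'|}{|\Lambda|}\,g_{\Lambda'}(\psi_{\Lambda'}-\psi_\Lambda).$$
Each $U_\Lambda$ has canonical mean zero. Telescoping gives
$$\langle g,\mathfrak a-\Phi(\mathfrak m)\rangle=\sum_{\text{all cells}}\frac{|\Lambda|}NU_\Lambda+\tilde O(\varepsilon).$$

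Expand $\Phi$ around $m_\Lambda$. The linear terms cancel, apart from the variation of $g$, which is $O(M/N)$. Since $(M/N)^2\lesssim1/M$,
$$|U_\Lambda|\le\tilde O(\ell^{1/2}/M)+C\max_{\Lambda'}(m_{\Lambda'}-m_\Lambda)^2.$$
By Hoeffding's inequality, $U_\Lambda/(N^\delta\ell^{1/2}M^{-1})$ has a bounded exponential moment under every canonical measure. For $0<\lambda\le c_1$, the entropy inequality and (4.2) therefore give
$$|\mu(U_\Lambda)|\preceq\ell^{1/2}M^{-1}\big(\lambda+M^2I_\Lambda/\lambda\big).$$
Choose $\lambda\asymp M^{3/2}/N$. Each level then contributes $\tilde O\big(\ell^{1/2}M^{1/2}N^{-1}(1+I)\big)\preceq\varepsilon(1+I)$, and there are $O(\log N)$ levels.

Next, $\Phi(\mathfrak m)-\Phi(\rho)=D(\rho)v+O(v^2)$. Finally, summation by parts within the top cells gives
$$\langle\pi-\mathfrak m,D(\rho)g\rangle=N^{-1}\sum_x\theta_x(\eta_x-\eta_{x+1})+O(\ell/N),\qquad|\theta_x|\lesssim N^{1/3}.$$
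By (1.3), the first term has mean $O(N^{-2/3}\sqrt I)$. ∎

### 4.3 Entropy and low modes

Let $\nu_\rho$ be the product measure with marginals $\rho(x/N)$. Let $h_1,h_2,\dots$ be the admissible orthonormal eigenfunctions of $-\partial_u^2$. Let $\Pi$ be the projection on the first $n=\lceil AN^{1/3}\rceil$ of them, where $A$ is a constant. Put $X_i=X(h_i)$ and $X^\Pi=\sum_{i\le n}X_ih_i$.

**Lemma 4.3.**

(a) $H(\mu|\nu_\rho)\lesssim N^{1/3}(\log N+I)+N\mu\|v\|^2$.

(b) Given $\delta_0>0$, if $A$ is large enough there is a function $\zeta(\eta)\ge0$ with $\mu(\zeta^2)\preceq\varepsilon(1+I)$ such that
$$\|X^\Pi-v\|\le\delta_0\|v\|+\zeta,\qquad\|\Pi(\mathfrak a-\Phi(\mathfrak m))\|\le\zeta .$$

*Proof.* Let $\bar\mu$ be the average of $\mu$ over permutations within all top cells. Tensorizing (F1) gives $H(\mu|\bar\mu)\lesssim N^{1/3}I$. Conditionally on $\mathfrak m$, the law of the blocks under $\bar\mu$ is at most $N^{CN^{1/3}}\nu_{\mathfrak m}$. Here $\nu_{\mathfrak m}$ is the product measure with those densities.

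(a) First replace $\rho$ by an approximation $\tilde\rho$ that is constant on top cells. Then
$$\log(\bar\mu/\nu_{\tilde\rho})\lesssim N^{1/3}\log N+N\|\mathfrak m-\tilde\rho\|^2.$$
For profiles $\rho_1,\rho_2$ bounded away from $0$ and $1$, the entropy inequality gives
$$H(\mu|\nu_{\rho_2})\le2H(\mu|\nu_{\rho_1})+C\sum_x(\rho_1-\rho_2)^2(x/N).\tag{4.8}$$
Since $\|\rho-\tilde\rho\|_\infty\lesssim N^{-1/3}$, part (a) follows.

(b) The corrections $F_k$ contribute $O(n^3\ell^2/N^2)\lesssim\varepsilon$ to $\|X^\Pi-v\|^2$. What remains is $\Pi(\pi-\mathfrak m)-(1-\Pi)v$.

Up to $O(N^{-1/3})$, $v$ is a step function with steps of length $\asymp N^{-1/3}$. Multiply each step by a rescaled cutoff. This approximates it, with relative error $\delta_0/2$, by a function in $H_0^1$ whose derivative has relative norm $O(N^{1/3})$. For large $A$, therefore, $\|(1-\Pi)v\|\le\delta_0\|v\|+CN^{-1/3}$.

Now fix $\mathfrak m$, and consider the $n$-dimensional vectors $\Pi(\pi-\mathfrak m)$ and $\Pi(\mathfrak a-\Phi(\mathfrak m))$ under $\nu_{\mathfrak m}$. Up to errors of squared norm $\tilde O(1/N)$, each is a sum of independent centred terms. By Proposition 3.1(3), each such sum $\mathsf z$ is sub-Gaussian in every direction, with variance proxy $\tilde O(1/N)$.

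Gaussian integration gives $\nu_{\mathfrak m}\big(\exp(N^{1-\delta}\|\mathsf z\|^2)\big)\le C^n$. The entropy inequality relative to $\bar\mu$ then gives $\mu\|\mathsf z\|^2\preceq N^{-2/3}(1+I)$. ∎

### 4.4 The noise

Write $\Gamma(X)=\mathcal LX^2-2X\mathcal LX$.

**Lemma 4.4.** For admissible $\varphi$, we have $N\mu(\Gamma(X(\varphi)))\lesssim\|\varphi\|_{C^1}^2(1+I)$. Moreover, with $o(1)$ uniform in $\mu$,
$$\big|N\mu(\Gamma(X(\varphi)))-\gamma(\varphi,\varphi)\big|\lesssim\|\varphi\|_{C^2}^2\Big(o(1)+N^{-1/20}I+(\mu\|v\|^2)^{1/2}\Big).$$

*Proof.* The exchanges contribute $N^{-1}\sum_xc_x(N^2\nabla_xX)^2$ to $N\Gamma$, where
$$N^2\nabla_xX=N\big(\varphi(\tfrac{x+1}N)-\varphi(\tfrac xN)\big)(\eta_x-\eta_{x+1})+\sum_k\varphi'(u_k)\nabla_xF_k.$$
By (4.3), (F2) and Proposition 3.1(4), $\mu\big(\sum_x(\nabla_xF_k)^2\big)\lesssim\ell+\ell^7I_\Lambda$ for an interval $\Lambda$ of length $6\ell$. The reservoirs contribute $O(\|\varphi\|_{C^1}^2)$. This proves the first bound.

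For the second, assume $\|\varphi\|_{C^2}\le1$. A density reservoir contributes $O(1/N)$. A current reservoir contributes $|\kappa_b|\varphi(b)^2+O(d_b+\ell^2/N)$, and $d_b$ is controlled by (4.5).

Freezing $\varphi'$ at the nearest $u_k$ changes $N^2\nabla_xX$ by $O(\ell^3/N)$. So, up to an error of mean $O(N^{-1/20}(1+I))$, the exchanges contribute
$$\frac\ell N\sum_{k=3}^{p-1}\varphi'(u_k)^2G_k.$$

The function $G_k$ depends on $4\ell$ sites and is $O(\ell^4)$. Choose an interval $\Lambda_k$ of length $\lfloor N^{2/5}\rfloor$ containing these sites. The average over $k$ of $\ell^4|\Lambda_k|^2I_{\Lambda_k}$ is $O(N^{-1/10}I)$. By (4.3), we may replace $G_k$ by its canonical mean in $\Lambda_k$.

By (F2) and Proposition 3.1(4), that mean is bounded and equals
$$2\sigma(\rho(u_k))+o(1)+O\big(|m_{\Lambda_k}-\rho(u_k)|\big).$$
Split the $\Lambda_k$ into $O(N^{2/5}/\ell)$ families of disjoint intervals, and apply the entropy inequality to each family. The average of $\mu\big((m_{\Lambda_k}-\rho(u_k))^2\big)$ is then $O\big(N^{-2/5}+H(\mu|\nu_\rho)/N\big)$. Lemma 4.3(a) finishes the proof. ∎

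## 5. A priori bounds along the evolution

Let $\mu_t$ be the law of the process. Time integrals are over a bounded interval. For the stationary measure, each integrated bound is a bound on $\mu_N$ itself.

The action $\vartheta$ of a current reservoir changes at most one site and is at most $N$-to-one. Let $f=\mu/\nu$, where $\nu$ is a product measure with densities bounded away from $0$ and $1$. If $E$ is an event with $\vartheta E\subset E$, Jensen's inequality gives
$$\mu\big(1_E\log(f\circ\vartheta/f)\big)\le\mu(E)\log(CN).\tag{5.1}$$

**Lemma 5.1.** For every initial law, $\int I(\mu_t)\,dt\lesssim\log N$.

*Proof.* Let $\nu$ be a product measure whose chemical potential is bounded, affine in $x$, and matches $\alpha_b$ at density ends. By entropy dissipation and (5.1),
$$\partial_tH(\mu_t|\nu)\le-c_1NI+CN\sum_x|\mu_t(j_x)|+CN\log N.$$
Now use $\sum_x|\mu_t(j_x)|\lesssim\sqrt I$ and $H(\mu_0|\nu)\lesssim N$. ∎

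**Lemma 5.2.** In the setting of Theorem 1 or Theorem 2, $\int\mu_t\|v\|^2\,dt\preceq\varepsilon$.

*Proof.* Let $\lambda_i$ be the eigenvalue of $h_i$, with a zero eigenvalue replaced by $1$. Then $\lambda_i\asymp i^2$. Put
$$\mathcal V=\tfrac12\sum_{i\le n}X_i^2/\lambda_i,\qquad\varphi=\sum_{i\le n}X_ih_i/\lambda_i .$$
By Lemma 4.1,
$$(\partial_t+\mathcal L)\mathcal V=\langle\varphi'',\mathfrak a-\Phi(\rho)\rangle+\operatorname{Res}(\varphi)+\sum_{i\le n}\frac{X_i\operatorname{Err}(h_i)}{\lambda_i}+\sum_{i\le n}\frac{\Gamma(X_i)}{2\lambda_i}.$$
Suppose first that there is a density end, so that $\varphi''=-X^\Pi$. We bound the four terms in turn.

*First term.* Since $(\Phi(\mathfrak m)-\Phi(\rho))v\ge c_-v^2$, Lemma 4.3(b) bounds it by $-(c_--C\delta_0)\|v\|^2+C_{\delta_0}\zeta^2$.

*Second term.* Since $\varphi'(b)=0$,
$$\varphi(y_b)-\varphi(b)=-\int|u-y_b|\,X^\Pi(u)\,du,$$
where the integral is over the interval between $y_b$ and $b$. If $X^\Pi$ is replaced by $v$, the contribution to $\operatorname{Res}$ is at most $CN^{-2/3}$, by the sign property stated before (4.5). Hence
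$$\operatorname{Res}(\varphi)\le C\sum_bd_b^{3/2}\|X^\Pi-v\|+CN^{-2/3}\le C\delta_0\|v\|^2+C_{\delta_0}(\zeta^2+\varepsilon).$$

*Third term.* Write $X_i=w^+-w^-$ with $w^\pm=(\pm X_i)_++N^{-1/3}$. We have $|X_i|\lesssim1$ and $|\nabla_xX_i|\lesssim n\ell^2/N^2$. So (4.1) gives $I(w^\pm\mu_t)\lesssim1+I(\mu_t)$. The masses of $w^\pm\mu_t$ are at most
$$\beta=(\mu_t\|X^\Pi\|^2)^{1/2}+N^{-1/3}.$$
Apply Lemma 4.1 to these measures, using $S\le I/N$ and $\ell^{-3}+n\ell/N\lesssim\sqrt{\ell/N}$:
$$|\mu_t(X_i\operatorname{Err}(h_i))|\preceq i\Big(\sqrt{\beta(1+I)\ell/N}+\varepsilon(1+I)\Big).$$
Summing against $1/\lambda_i$ costs a logarithm. By Young's inequality and $(\ell/N)^{2/3}\asymp\varepsilon$, the total is at most $\delta_0\beta^2+\tilde O(\varepsilon(1+I))$.

*Fourth term.* By Lemma 4.4, its mean is $O\big(n(1+I)/N\big)$.

If both ends are current reservoirs, then $\varphi''=-X^\Pi+X(1)$, and $\varphi$ need not vanish at the opposite endpoint. Since $|X(1)|+\|\varphi\|_\infty\lesssim\sqrt{\mathcal V}$, this adds $O\big(\sqrt{\mathcal V}(\|v\|+\zeta+N^{-1/3})\big)$ to the first two terms.

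Taking $\delta_0$ small, we obtain
$$\partial_t\,\mu_t(\mathcal V)\le-c_1\,\mu_t\|v\|^2+C'\mu_t(\mathcal V)+\tilde O\big(\varepsilon(1+I(\mu_t))\big),$$
with $C'=0$ if there is a density end.

In Theorem 1 we have $\mu_0(\mathcal V)\lesssim1/N$, so Gronwall's lemma and Lemma 5.1 give the claim. In Theorem 2 the left side vanishes and $C'=0$, so the claim follows from Lemma 5.1. ∎

The bound $S\le I/N$ is too weak for the central limit theorem. The next lemma shows that the Fisher information does not concentrate at the boundary.

**Lemma 5.3.** For any initial law such that $\int\mu_t\|v\|^2\,dt\preceq\varepsilon$, we have $\int S(\mu_t)\,dt\preceq N^{-71/60}$.

*Proof.* Consider a left density end. Put $\nu=\nu_{\alpha_0}$ and $f=\mu_t/\nu$, which is positive at positive times. Let $f_k$ be the marginal density of the sites $>k$, and let $g=f/f_k$. Then $H_k=\mu_t(\log g)$ is the conditional relative entropy of the first $k$ sites given the rest. It increases with $k$, and $0\le H_k\lesssim k$.

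Take $r=\lceil N^{49/60}\rceil$. Apply (4.8) to the profile that equals $\alpha_0$ on the first $r$ sites and $\rho$ elsewhere. With Lemmas 4.3(a) and 5.1, this gives
$$\int H_r\,dt\preceq N\varepsilon+r^3/N^2\lesssim N^{9/20}.\tag{5.2}$$

For $1\le k\le r$ we have $\partial_tH_k=\mu_t(\mathcal L\log g)$. We sort the transitions into four classes.

1. The left reservoir and the bonds $x<k$ do not change $f_k$. They contribute at most $-c_1N^2\sum_{x<k}I_x$.

2. Transitions that depend on and change only sites $>k$ contribute at most $0$. This follows from $\log z\le z-1$, since $g$ integrates to one over the first $k$ sites.

3. A right current reservoir belongs to class 2, except on the event that the sites $>k$ are all full or all empty. By (5.1), that event contributes $O(N\log N\,\mu_t\|v\|^2)$. The time integral of this is $O(r)$.

4. There remain the bonds $k\le x\le k+R$. Let a prime denote evaluation at $\eta^{x,x+1}$. Symmetrization gives
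$$\mu_t(c_x\nabla_x\log g)=\nu\big(c_x1_{f>f'}(f-f')\log(g'/g)\big).$$
On $\{f>f'\}$, use $f-f'\le2\sqrt f\,|\nabla_x\sqrt f|$ and $\log z\le2(\sqrt z-1)$. The integrand is then at most
$$4c_x|\nabla_x\sqrt f|\,\big(\sqrt{g'f_k}-\sqrt f\big)_+\le4c_x|\nabla_x\sqrt f|\,\sqrt{g'}\,|\nabla_x\sqrt{f_k}|.$$
The function $\nabla_x\sqrt{f_k}$ depends only on sites $\ge k$, and $\nu(g\mid\text{sites}\ge k)\lesssim1$. Since $\nabla_xf_{k+R+1}=0$, we also have
$$\nu\big((\nabla_x\sqrt{f_k})^2\big)\le4\,\nu\big((\sqrt{f_k}-\sqrt{f_{k+R+1}})^2\big)\le4(H_{k+R+1}-H_k).$$
So this bond contributes at most $CN^2\sqrt{I_x\,(H_{k+R+1}-H_k)}$.

Put $k_i=i(R+1)$ and
$$s_i=\int\sum_{x<k_i}I_x\,dt,\qquad\delta_i=\int(H_{k_{i+1}}-H_{k_i})\,dt.$$
Integrating in time gives
$$s_i\le Cr/N^2+C\sqrt{(s_{i+1}-s_i)\,\delta_i}.$$

Let $i_0=\lfloor r/(2R+2)\rfloor$. If $s_{i_0}\le2Cr/N^2$ we are done, because $r/N^2\asymp N^{-71/60}$. Otherwise
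$$s_{i+1}\ge s_i(1+c_1s_{i_0}/\delta_i)\qquad\text{for }i_0\le i<2i_0.$$
By (5.2), at least half of these indices satisfy $\delta_i\preceq N^{9/20}/r$. By Lemma 5.1, $s_{2i_0}/s_{i_0}\le N^2$. Taking logarithms gives $s_{i_0}\preceq N^{9/20}/r^2\asymp N^{-71/60}$. The right end is treated in the same way. ∎

## 6. Proofs of Theorems 1 and 2

Let $\varphi_\tau$, $s\le\tau\le t$, be a finite linear combination of functions $\mathcal T_{\tau,t'}\varphi$, with $t'\ge t$ and $\varphi\in C_c^\infty(0,1)$. Since $D(\rho)\in C^{1,2}$, Schauder theory [LSU, Ch. IV, §5] shows that $\|\varphi_\tau\|_{C^3}$ is bounded.

Put $\tilde Y_\tau=\sqrt N\,X(\varphi_\tau)$. It differs from $Y_\tau(\varphi_\tau)$ by $O(\ell/\sqrt N)$, and its jumps are $O(N^{-1/2})$. Hence
$$(\partial_\tau+\mathcal L)e^{i\tilde Y}=e^{i\tilde Y}\Big(i\,(\partial_\tau+\mathcal L)\tilde Y-\tfrac12\big(1+O(N^{-1/2})\big)\Gamma(\tilde Y)\Big).\tag{6.1}$$
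By Lemma 4.1 and the backward equation,
$$\frac{(\partial_\tau+\mathcal L)\tilde Y}{\sqrt N}=\langle\varphi_\tau'',\mathfrak a-\Phi(\rho)\rangle-\langle\pi-\rho,D(\rho)\varphi_\tau''\rangle+\operatorname{Err}(\varphi_\tau)+\operatorname{Res}(\varphi_\tau)+O\Big(\|\varphi_\tau\|_{C^3}\frac\ell N\Big).$$
Since $\varphi_\tau'(b)=0$ at current ends, (4.5) gives $|\operatorname{Res}(\varphi_\tau)|\lesssim\|\varphi_\tau\|_{C^2}(N^{-2/3}+\|v\|^2)$.

The function $e^{i\tilde Y}$ is a linear combination of the weights $w=1$, $2+\cos\tilde Y$ and $2+\sin\tilde Y$. Since $|\nabla_x\tilde Y|\lesssim\ell^2N^{-3/2}\lesssim1/N$, (4.1) gives
$$I(w\mu_\tau)\lesssim1+I(\mu_\tau),\qquad S(w\mu_\tau)\lesssim S(\mu_\tau)+\ell/N^2.$$
Apply Lemmas 4.1, 4.2 and 4.4 to the normalized measures $w\mu_\tau$. By (6.1), the function $z(\tau)=\mu_\tau(e^{i\tilde Y_\tau})$ satisfies
$$\big|z'(\tau)+\tfrac12\gamma_\tau(\varphi_\tau,\varphi_\tau)\,z(\tau)\big|\lesssim\|\varphi_\tau\|_{C^3}\,\mathcal R_N(\tau),\tag{6.2}$$
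where, with $I$ and $S$ evaluated at $\mu_\tau$,
$$\mathcal R_N=\tilde O\Big(\sqrt N\big[(\ell^{-3}+\varepsilon)(1+I)+\sqrt{\ell S}+\mu_\tau\|v\|^2\big]\Big)+N^{-1/20}I+(\mu_\tau\|v\|^2)^{1/2}+o(1).$$
Section 5 shows that $\int\mathcal R_N\,d\tau\to0$, because
$$\sqrt N\,\ell^{-3}\asymp N^{-1/40},\qquad\sqrt N\,\varepsilon=N^{-1/20},\qquad\sqrt{N\ell\,N^{-71/60}}\asymp N^{-1/240}.$$

**Proof of Theorem 1.** Let $\Xi\in[1,3]$ be a function of the trajectory up to time $s$; it may depend on $N$. For $\tau\ge s$, the measures $\mathbb E[\Xi;\eta(\tau)\in\cdot\,]/\mathbb E\Xi$ solve the forward equation and are at most $3\mu_\tau$. They inherit the bound of Lemma 5.2, so Lemmas 5.1 and 5.3 apply to them as well. Thus (6.2) holds for them, uniformly in $\Xi$.

Integrate (6.2) and take linear combinations. For every uniformly bounded complex function $\Xi$ of the past, we obtain
$$\mathbb E\big[\Xi\,e^{iY_t(\varphi_t)}\big]=\mathbb E\big[\Xi\,e^{iY_s(\varphi_s)}\big]\exp\Big(-\tfrac12\int_s^t\gamma_\tau(\varphi_\tau,\varphi_\tau)\,d\tau\Big)+o(1).$$

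Given times $t_1<\dots<t_k$ and test functions $\psi_1,\dots,\psi_k$, put $\varphi_\tau=\sum_{l:\,t_l\ge\tau}\mathcal T_{\tau,t_l}\psi_l$. Apply the last identity on each interval between consecutive times, starting from the final one and ending at time $0$. For every bounded function $\Xi$ of the initial configuration, this gives
$$\mathbb E\Big[\Xi\exp\Big(i\sum_l\big(Y_{t_l}(\psi_l)-Y_0(\mathcal T_{0,t_l}\psi_l)\big)\Big)\Big]=\mathbb E[\Xi]\,\exp\Big(-\tfrac12\int_0^{t_k}\gamma_\tau(\varphi_\tau,\varphi_\tau)\,d\tau\Big)+o(1).$$
This is the assertion. ∎

**Proof of Theorem 2.** The operator $\mathcal A=D(\bar\rho)\partial_u^2$ is self-adjoint in $L^2(du/D(\bar\rho))$. It has a spectral gap because one end is Dirichlet. With Schauder estimates, this gives $\|e^{\tau\mathcal A}\varphi\|_{C^3}\lesssim e^{-c_1\tau}$.

Apply (6.2) to $\mu_N$, with test function $e^{(t-\tau)\mathcal A}\varphi$. Now $\mathcal R_N$ does not depend on time and tends to zero. So, uniformly in $t$,
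$$\mu_N\big(e^{i\sqrt NX(\varphi)}\big)=\mu_N\big(e^{i\sqrt NX(e^{t\mathcal A}\varphi)}\big)\exp\Big(-\tfrac12\int_0^t\gamma(e^{\tau\mathcal A}\varphi,e^{\tau\mathcal A}\varphi)\,d\tau\Big)+o(1).$$
Let $t\to\infty$ at fixed $N$. The first factor on the right tends to $1$. Letting $N\to\infty$ then proves the Gaussian limit, and joint convergence follows by linearity in $\varphi$.

For two density reservoirs and $\varphi_t=e^{t\mathcal A}\varphi$, integration by parts gives
$$\frac d{dt}\int\chi(\bar\rho)\varphi_t^2=2\int\sigma(\bar\rho)\varphi_t\varphi_t''=-\gamma(\varphi_t,\varphi_t)+\int\partial_u^2[\sigma(\bar\rho)]\,\varphi_t^2 .$$
Integrating in time yields (1.2).

Finally, take $\varphi(u)=u$ in the algebraic identity (4.6). By stationarity, $\mu_N(LF_k)=0$ and $\mu_N(j_x)$ does not depend on $x$. The estimates in the proof of Lemma 4.1 do not use $\varphi(b)=0$. Together with Section 5, they give
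$$N\mu_N(j_x)=\Phi(\alpha_0)-\Phi(\alpha_1)+\tilde O(N^{-1/2-1/240}).\qquad∎$$
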